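# THE CRITICAL WINDOW FOR STRONGLY CORRELATED GAUSSIAN FIELDS WITH SEPARATED SCALES

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study level-set percolation for stationary Gaussian fields on $\mathbb Z^d$, $d\ge3$, obtained by superposing short-range fields that live on well separated scales. Their covariance is comparable to $|x|^{-a}$ for a small $a>0$. We prove that crossing probabilities at scale $L$ pass from $1$ to $0$ in a window of width exactly $L^{-a/2}$, with matching Gaussian bounds on both sides. It follows that the correlation length exponent equals $2/a$, as predicted by Weinrib, and that there is no percolation at the critical height. The proof uses neither planarity nor exact formulas.

## 0 Introduction

For the level sets of the massive Gaussian free field, Rodriguez [Ro] proved a 0–1 law for annulus crossing probabilities. He singled out two problems: sharpness of the phase transition, and the behavior near criticality. Sharpness has since been proved for the massless free field [DGRS] and for a large class of short-range fields [Se]. Those proofs do not locate the critical window.

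When the covariance decays like $|x|^{-a}$ with $a$ small enough, Weinrib [We] predicted that the correlation length diverges like $|h-h_*|^{-2/a}$; see [CDPR] for the conjectural picture. In dimension $d\ge 3$ this has been confirmed for the free field on cable systems [DPR], where exact formulas are available. Continuity of the transition was recently proved for Bernoulli percolation through the inequality conjectured in [KN], see [Bl], [Go]. That argument uses that revealing one cluster can only hinder the others, which fails for Gaussian level sets. We know of no Gaussian field on $\mathbb Z^3$ with non-summable covariance for which the exponent, or continuity, has been established. This article supplies a family of such fields in every dimension $d\ge3$.

We now describe the model. Fix a Lipschitz function $q:\mathbb R^d\to[0,\infty)$, supported in $[-\frac12,\frac12]^d$, with $\int q^2=1$. Let $\rho\in(0,1)$, let $M\geq 2$ be an integer, and put
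$$L_j=M^j,\qquad \sigma_j=\rho^j=L_j^{-a/2},\qquad a=\frac{2\log(1/\rho)}{\log M}.$$
With $Z_{j,y}$ independent standard Gaussian variables, define for $x\in\mathbb Z^d$
$$f_j(x)=L_j^{-d/2}\sum_{y\in\mathbb Z^d}q\Big(\frac{x-y}{L_j}\Big)Z_{j,y},\qquad \varphi=\sum_{j\ge1}\sigma_jf_j. \tag{0.1}$$
The field $\varphi$ is stationary and positively correlated. Write $|\cdot|$ for the $\ell^\infty$-norm and $B(x,r)$ for its closed balls. The covariance of $f_j$ at distance $|x|$ vanishes if $|x|\ge L_j$, and equals $1+O((1+|x|)/L_j)$ otherwise. Summing over $j$ gives
$$\Big(1-\frac CM\Big)\rho^4\le(1-\rho^2)\,|x|^{a}\,\mathbb E[\varphi_0\varphi_x]\le1+\frac CM,\qquad x\ne0. \tag{0.2}$$
Thus, for $\rho$ near $1$ and $M$ large, the covariance is uniformly close in ratio to a pure power.

Let $\overset{\ge h}{\longleftrightarrow}$ denote connection by a nearest-neighbor path in $\{\varphi\ge h\}$, and set
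$$h_*=\inf\{h:\mathbb P[0\overset{\ge h}{\longleftrightarrow}\infty]=0\},\qquad p_L(h)=\mathbb P\big[B(0,L)\overset{\ge h}{\longleftrightarrow}B(0,2L)^c\big].$$

**Theorem 0.1** $(d\ge3,\ 0<\rho_0<\frac12)$. *There exists $M_0=M_0(d,q,\rho_0)$ such that the following holds for all $\rho\in[\rho_0,1-\rho_0]$ and $M\ge M_0$. The height $h_*$ is finite, and for all $h\in\mathbb R$ and $L\ge M^2$, with $\lambda=(h-h_*)L^{a/2}$,*
$$c\,e^{-C\lambda_+^2}\le p_L(h)\le C e^{-c\lambda_+^2},\qquad c\,e^{-C\lambda_-^2}\le1-p_L(h)\le Ce^{-c\lambda_-^2}. \tag{0.3}$$

In particular, critical crossing probabilities stay away from $0$ and $1$ at all scales, in every dimension $d\geq 3$. All sufficiently small values of $a$ occur in the theorem.

**Theorem 0.2.** *In the setting of Theorem 0.1, let $\xi(h)=|h-h_*|^{-2/a}$.*

*i) For all $h\ne h_*$ and $L\ge2M^2$,*
$$cL^{-d}e^{-C(L/\xi(h))^a}\le\mathbb P\big[0\overset{\ge h}{\longleftrightarrow}B(0,L)^c,\ \text{the cluster of $0$ is finite}\big]\le Ce^{-c(L/\xi(h))^a}. \tag{0.4}$$

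*ii) There is no percolation at $h_*$. More precisely, for $L\ge1$ and $\varepsilon\in(0,1]$,*
$$cL^{-d}\le\mathbb P[0\overset{\ge h_*}{\longleftrightarrow}B(0,L)^c]\le CL^{-c},\qquad c\,\varepsilon^{2d/a}\le\mathbb P[0\overset{\ge h_*-\varepsilon}{\longleftrightarrow}\infty]\le C\varepsilon^{c}. \tag{0.5}$$

Decay at rate $(h-h_*)^2L^a$ for a fixed subcritical height appears in [MS]. The point of (0.4) is that the constants are uniform up to $h_*$, on both sides. These theorems do **not** cover the free field, for which $a=d-2$, and the separation of scales in (0.1) is essential to our argument, see Remark 4.2.

We now outline the proof. We show by induction on $k$ that the sum of the first $k-1$ layers, observed at scale $L_k$, has a critical window of width at most $2\sigma_k$. Given this, the $k$-th layer can connect all long paths in a box of size $L_k$, or block them, at a cost that does not depend on $k$. At scale $L_k$ the model therefore has uniform finite energy. A sharpness argument with uniform constants then shrinks the window by the factor $\rho$ by the time one reaches scale $L_{k+1}$. A large subdivision parameter plays a related role in fractal percolation [FG].

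Two difficulties have to be overcome. First, finite energy must be available without conditioning on the Gaussian field. For this we use a covariance inequality, Lemma 3.1, close in spirit to the comparison of influences in [Ro, Proposition 3.2]. Second, a box of size $L_k$ may a priori contain a number of long clusters that grows with $k$, and the induction has to control all of them. We carry a bound on this number through the induction, using an exploration martingale as in [AKN].

Section 1 collects notation and coarse-graining facts. Section 2 proves the uniform sharpness estimate for an auxiliary model. Section 3 transfers it to the field and completes the induction. Section 4 contains the proofs of Theorems 0.1 and 0.2.

Throughout, $M$ is assumed large. Constants $c,C$ depend on $d,q,\rho_0$ and on any parameter indicated, but not on $k$ or $M$. The exceptions are Theorems 0.1 and 0.2 and their proofs, where constants may depend on $M$ and $\rho$.

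## 1 Notation and preliminaries

Let $\varphi^k=\sum_{j\le k}\sigma_jf_j$, with $\varphi^0=0$. In Sections 1–3 we fix $k\ge1$ and rescale space by $L_k$. Sites now belong to $\mathbb L=L_k^{-1}\mathbb Z^d$, and
$$f(x)=f_k(L_kx),\qquad\psi(x)=\sigma_k^{-1}\varphi^{k-1}(L_kx),\qquad\phi=\psi+f .$$
For $z\in\mathbb Z^d$, the *cell* $z$ is the set of sites in $z+[-\frac12,\frac12)^d$. Distances and adjacency between cells refer to their indices. Let $X_z$ be the collection of noise variables of the first $k$ layers located in cell $z$. The $X_z$ are i.i.d., and $\phi$ restricted to cell $z$ is an increasing function of the $X_{z'}$ with $|z'-z|\le1$. We use Harris' inequality for independent variables freely.

Let $W_z$ be $L_k^{-d/2}$ times the sum of the layer-$k$ noise variables in cell $z$. The $W_z$ are independent standard Gaussians. Adding $sL_k^{-d/2}$ to every layer-$k$ noise variable adds $s$ to each $W_z$ and $s\bar q$ to $f$, where $c\le\bar q\le C$. Doing so in one cell is a shift of Euclidean norm $|s|$. Since $q$ is Lipschitz, Dudley's bound and Gaussian concentration give the first inequality below. The second follows from it by the Cameron–Martin formula:
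$$\mathbb P\Big[\max_{B(x,25)}|f|\ge s\Big]\le Ce^{-cs^2},\qquad\mathbb P\Big[\min_{B(x,25)}f\ge s\Big]\ge ce^{-Cs^2},\qquad s\ge0. \tag{1.1}$$

For a set of sites $\mathcal O$, let $\mathsf C(\mathcal O;x,r)$ be the event that $\mathcal O$ contains a path from $B(x,r)$ to $B(x,2r)^c$. Let $\mathsf U(\mathcal O;x,r)$ be the event that the set $\mathcal O\cap B(x,3r)$ has both of the following properties:

- (a) it contains a path from $B(x,r/2)$ to $B(x,5r/2)^c$;
- (b) all its paths from $B(x,r)$ to $B(x,2r)^c$ lie in one of its clusters.

A cell $y$ is *good for $\mathcal O$* if $\mathsf U(\mathcal O;y,2)$ holds. If $y,y'$ are adjacent good cells, the path (a) of $y'$ is subject to (b) at $y$. This yields:

**(1.2)** *If $U$ is a connected set of good cells, then $\mathcal O\cap\bigcup_{y\in U}B(y,6)$ has a cluster that meets every $B(y,1)$, $y\in U$, and meets every path of $\mathcal O$ from $B(y,2)$ to $B(y,4)^c$, $y\in U$.*

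We also need standard contour estimates. Color the points of $\mathbb Z^d$ good or bad at random, so that sets at distance more than $30$ are colored independently and each point is bad with probability at most $p$. Two points are $*$-adjacent if they are at distance $1$. To *fill* a $*$-cluster $F$ of bad points means to add the finite components of its complement. A *hole* is a maximal filled cluster, and its *weight* is $|F|$. A point lying in no hole is *free*. Free points are good.

**Lemma 1.1.** *There is $\gamma=\gamma(d)\in(0,\frac12)$ such that, for $p\le\gamma$ and $s\geq 1$:*

*i) A given point lies in a hole of weight at least $s$ with probability at most $p^{cs}$. It is free with probability at least $\frac12$.*

*ii) A connected set without free points lies in a single hole. A hole of weight less than $s$ has diameter less than $s$, and contains no ball of integer radius $r$ with $r^{d-1}\ge s$.*

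*iii) Two free points joined by a path that meets only holes of weight less than $s$ are joined by a path of free points within distance $s$ of that path.*

*Proof.* At most $C^j$ $*$-connected sets of size $j$ contain or surround a given point, and each is entirely bad with probability at most $p^{j/61^d}$. This gives i). Distinct holes are not $*$-adjacent, and every coordinate line through a hole meets its cluster. This gives ii). For iii), reroute the path along the exterior $*$-boundaries of the holes it meets. The exterior $*$-boundary of a finite $*$-connected set is connected [Ti]. ∎

**Lemma 1.2** $(p\le\gamma)$. *Let $\mathcal O$ be a random set whose restriction to cell $z$ is determined by independent variables attached to the cells within distance $1$ of $z$.*

*i) If $n\ge2$ is an integer and $\mathbb P[\mathsf C(\mathcal O;x,n)]\le p$ for all $x\in\mathbb Z^d$, then $\mathbb P[\mathsf C(\mathcal O;0,R)]\le C(R/n)^dp^{cR/n}$ for $R\ge Cn$.*

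*ii) If each cell is good with probability at least $1-p$, then $\mathbb P[\mathsf U(\mathcal O;0,R)^c]\le CR^dp^{cR}$ for $R\ge C$.*

*Proof.* For i), call $x\in n\mathbb Z^d$ bad if $\mathsf C(\mathcal O;x,n)$ holds. A crossing at scale $R$ produces a connected set of bad points of diameter at least $R/n-1$ in this coarse lattice, and Lemma 1.1 applies.

For ii), we may assume that all holes meeting $B(0,3R)$ have weight less than $R/20$. The free cells of $B(0,2.8R)$ are then joined by free paths inside $B(0,2.9R)$. There are such cells in $B(0,R/4)$, outside $B(0,2.6R)$, and on every path from $B(0,R)$ to $B(0,2R)^c$. Now apply (1.2). ∎

## 2 A sharp threshold with uniform constants

In this section we work with an auxiliary model in which finite energy is built in at the scale of cells. Fix $\kappa\in(0,\frac12)$. Let $\mathcal D$ and $\mathcal B_s$ be independent Bernoulli sets of cells, of densities $\kappa$ and $s$, independent of $\phi$. We call their elements *deleted* and *wired* cells, and set
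$$\mathcal O_s=\mathcal O_s^h=\big(\{\phi\ge h\}\setminus\mathcal D\big)\cup\mathcal B_s .$$
Here $X_z$ is understood to include the two indicator variables of cell $z$. Auxiliary noise of this kind is also used in [DGRS] and [Se].

Put $r_M=\lfloor(\log M)^{3/4}\rfloor$. As $d\ge3$, we have $r_M^{d-1}\gg\log M$, while $e^{Cr_M}=M^{o(1)}$. Given a set $Y$ of cells, a set of sites is *$(Y,r)$-dense* if it is connected and meets $B(y,r)$ for every $y\in Y$.

**Proposition 2.1** $(0<\kappa<\frac12)$. *There is $n_0=n_0(\kappa)\ge10$ such that the following holds for $M\ge C(\kappa)$, all $k\geq 1$ and all $h\in\mathbb R$. Suppose that*
$$\mathbb P[\mathsf C(\mathcal O_0;0,n)]>\gamma/2\quad\text{for all integers }10\le n\le n_0. \tag{2.1}$$
*Let $Y$ be a connected set of at most $(20M)^d$ cells. Then, with probability at least $1-M^{-20d}$, the set $\mathcal O_\kappa$ contains a $(Y,r_M/2)$-dense set lying within distance $(\log M)^d$ of $Y$.*

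*Proof.* Constants may depend on $\kappa$. The argument has five steps. The first follows [DRT], the third adapts the exploration of [DERST] to finite-range dependence and finite volume, and the fourth follows [BT].

**Step 1: a lower bound on the one-arm probability.** Let $\pi_s(n)$ be the probability of the event $E$ that $\mathcal O_s$ contains a path from cell $0$ to $B(0,n)^c$. Put $\pi_s(0)=1$ and $\Sigma_s(n)=\sum_{i<n}\pi_s(i)$. By (2.1) and a union bound, $\pi_0(n)\ge cn^{-d}$ for $1\le n\le n_0$.

The OSSS inequality ([OSSS]; see [DRT] for general product spaces) states that $\operatorname{Var}(1_E)\le\sum_z\delta_z\,\mathrm{Inf}_z$. Here $\delta_z$ is the probability that a given algorithm determining $E$ reveals $X_z$, and $\mathrm{Inf}_z$ is the probability that resampling $X_z$ changes $1_E$. Exploring the clusters of a sphere of uniformly chosen radius in $\{1,\dots,n\}$ gives $\delta_z\le C\Sigma_s(n)/n$.

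The influence $\mathrm{Inf}_z$ is at most twice the probability that $E$ fails but would hold if the $3^d$ cells around $z$ were wired. Wiring these cells one at a time and using Russo's formula, we obtain $\sum_z\mathrm{Inf}_z\le C\,\partial_s\pi_s(n)$ for $s\in[\kappa/8,\kappa/2]$. Also $\pi_s(n)\le1-\kappa/2$, since cell $0$ may be deleted and not wired. Hence
$$\partial_s\pi_s(n)\ge c\,\frac{n}{\Sigma_s(n)}\,\pi_s(n),\qquad s\in[\kappa/8,\kappa/2].$$
Integrating $\partial_s\log\pi_s(n_0)$ over $[\kappa/8,\kappa/4]$ gives $\Sigma_{\kappa/4}(n_0)\ge cn_0/\log n_0$. For $s\in[\kappa/4,\kappa/2]$ and large $n_0$ it follows that
$$\partial_s\sum_{1\le n<n_0}\frac{\pi_s(n)}n\ \ge\ c\sum_{1\le n<n_0}\frac{\pi_s(n)}{\Sigma_s(n)}\ \ge\ c\log\Sigma_s(n_0)\ \ge\ c'\log n_0 .$$
Integrate once more and use that $\pi_s(n)$ decreases in $n$. This gives $\theta_0=\theta_0(\kappa)>0$ such that
$$\pi_{\kappa/2}(n)\ge\theta_0\quad\text{for all }n\le n_0^{\theta_0}. \tag{2.2}$$

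**Step 2: a box that reaches far with high probability.** Write $\omega=\mathcal O_{\kappa/2}$. Let $\delta_1>0$ and a function $F:\mathbb N\to\mathbb N$ be given. They will be chosen below, depending only on $\kappa$. We claim that, if $n_0$ is large, there is $r_0$ such that $n:=F(r_0)\le n_0$ and
$$\mathbb P\big[\omega\text{ contains a path from a cell within distance $r_0$ of $0$ to }B(0,20n)^c\big]\ge1-\delta_1. \tag{2.3}$$

Choose $J$ with $(1-\theta_0)^J\le\delta_1/2$. Define $\ell_1=1$, $\varrho_i=J(2\ell_i+5)$ and $\ell_{i+1}=20F(\varrho_i)+\varrho_i$. For some $i\le\lceil2J/\delta_1\rceil$ we have $\pi_{\kappa/2}(\ell_i)-\pi_{\kappa/2}(\ell_{i+1})\le\delta_1/(2J)$. Take $n_0$ so large that (2.2) covers all these scales.

Place $J$ cells at mutual distance at least $2\ell_i+5$ within distance $r_0:=\varrho_i$ of $0$. By independence, one of them is connected to distance $\ell_i$, except with probability $\delta_1/2$. The probability that one of them is connected to distance $\ell_i$ but not to distance $\ell_{i+1}$ is at most $\delta_1/2$. This proves (2.3).

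**Step 3: a surface-order bound.** Let $r=\lfloor(\log n)^{3/4}\rfloor$. We show that, if $n$ is large in terms of $r_0$,
$$\mathbb P\big[\mathcal O_{3\kappa/4}\text{ contains no path from }B(0,r)\text{ to }B(0,5n)^c\big]\le e^{-c(r_0)r^{d-1}}. \tag{2.4}$$

We add three independent sprinklings to $\omega$. Each cell is opened, and called a *seed cell*, with probability $\kappa/16$. For each $z$, the union of the cells within distance $5$ of $z$ is opened with probability $\eta$; we call it a *small link*. *Large links* are defined in the same way, with $12$ in place of $5$. For small $\eta=\eta(\kappa)$, each family of links is dominated by wired cells of density $\kappa/16$. To see this, give each cell one independent bit for every link that contains it. So the total configuration is dominated by $\mathcal O_{3\kappa/4}$.

Choose $T_0$, and then $\delta_1$, such that
$$(1-\eta)^{T_0}\le\eta/8,\qquad\sqrt{\delta_1}\,(2/\kappa)^{T_0}\le\eta/8 .$$
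Choose $b=b(r_0)$ such that, among $b$ disjoint sets of at most $(2r_0+13)^d$ cells, one consists only of seed cells with probability at least $1-\eta/8$. Fix a family of at least $c(r_0)r^{d-1}$ lines of cells, parallel to $e_1$, passing through $B(0,r)$, at mutual distance at least $2r_0+13$. Let $m$ be the integer part of their number divided by $b+1$.

Let $\mathscr C$ be the cluster of $B(0,r-1)$ in the total configuration, with this box regarded as open. Call a site *grounded* if it lies outside $B(0,6n)$, or is connected to the complement of this ball without using large links. Let $\mathcal E$ be the event that $\mathscr C\subset B(0,5n)$ and that at least $m$ large links, open or not, contain both a site of $\mathscr C$ and a grounded site.

Condition on everything except the large links, and explore $\mathscr C$. On $\mathcal E$ we reveal at least $m$ large links containing a grounded site, and all such revealed links are closed. Hence $\mathbb P[\mathcal E]\le(1-\eta)^m$. Therefore (2.4) follows once we show that
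$$\mathbb P[\mathcal E]\ge(1-\eta/2)^m\,\mathbb P[\mathscr C\subset B(0,5n)]. \tag{2.5}$$

To this end, explore $\mathscr C$ and suppose that $\mathscr C\subset B(0,5n)$. Let $S$ be the set of cells within distance $10$ of a cell met by $\mathscr C$. We grow a set $H$ of cells, each containing a grounded site, starting from $H=\{z:|z|>6n\}$. Let $H^+$ be the set of cells within distance $3$ of $H$, and let $\Omega$ be the set of cells outside $S\cup H^+$. A cell is *touched* if it belongs to $H^+\setminus S$ and is adjacent to $S$. The large link centered at a touched cell is of the kind counted in $\mathcal E$. It thus suffices to describe a round which, as long as fewer than $m$ cells are touched, produces a new touched cell with conditional probability at least $1-\eta/2$.

At the start of each round, $\omega$ restricted to $\Omega$ and the small links centered in $\Omega$ will be independent of the past. Let $\partial_S$ and $\partial_H$ be the sets of cells of $\Omega$ adjacent to $S$ and to $H^+$, respectively. For $y\in\Omega$, let $\beta(y)$ be the component of $y$ in $\{z\in\Omega:|z-y|\le r_0\}$. For sets of cells $\beta$ and $\partial$, write $\beta\to\partial$ if they intersect or are joined by a path of $\omega$ inside $\Omega$.

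If $\beta(y)$ is not a full cube, it intersects $\partial_S\cup\partial_H$. If it is a full cube, (2.3) applies. In either case $\mathbb P[\beta(y)\to\partial_S\cup\partial_H]\ge1-\delta_1$. By Harris' inequality, one of the events $\beta(y)\to\partial_S$ and $\beta(y)\to\partial_H$ has probability at least $1-\sqrt{\delta_1}$.

On each line of our family, consider the cell following the last cell of $S$. This cell is touched for fewer than $m$ lines. Each of the other lines contains a path in $\Omega$ from $\partial_S$ to $\partial_H$. Along this path there are equal or consecutive cells $y,y'$ such that the connected set $\beta=\beta(y)\cup\beta(y')$ satisfies
$$\mathbb P[\beta\to\partial_S]\ge1-\sqrt{\delta_1},\qquad\mathbb P[\beta\to\partial_H]\ge1-\sqrt{\delta_1}. \tag{2.6}$$
Select such sets $\beta$ on $b$ lines not used in earlier rounds. This is possible by the choice of $m$. Their $5$-neighborhoods are disjoint, and the seed variables there are unrevealed. With probability at least $1-\eta/8$, one of these neighborhoods consists of seed cells. Fix the corresponding $\beta$.

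Let $K$ be the union of $\beta$ with the clusters of $\omega\cap\Omega$ that meet it. By (2.6), $K$ visits $\partial_S$ with probability at least $1-\eta/8$. It remains to ground $K$. If $\beta$ intersects $\partial_H$, its $5$-neighborhood contains a cell of $H$, so $K$ is grounded.

Otherwise, define $K'\subset K$ like $K$, but inside $\Omega\setminus\partial_H$. Let $T$ be the number of cells of $\partial_H$ containing a neighbor of a site of $K'$. Given $K'$, these cells are all deleted and not wired with probability at least $(\kappa/2)^T$, and in that case $\beta\not\to\partial_H$. By (2.6),
$$\mathbb P[T\le T_0]\le\sqrt{\delta_1}(2/\kappa)^{T_0}\le\eta/8 .$$
Reveal the small links centered at these $T$ cells. If one of them is open, $K$ is grounded. When $T>T_0$, this fails with probability at most $\eta/8$.

Thus, with probability at least $1-\eta/2$, the set $K$ is grounded and visits $\partial_S$. We then add the cells met by $K$ to $H$, which creates a new touched cell. The variables $X_z$ revealed in this round lie within distance $2$ of the new $H$, and the revealed small links are centered in the new $H^+$. So the independence needed for the next round holds. This proves (2.5), and hence (2.4).

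**Step 4: merging.** Realize $\mathcal O_\kappa$ so that it contains $\mathcal O_{3\kappa/4}$ and an independent set of *extra* wired cells of density $\kappa/4$. For $y\in\mathbb Z^d$, let $\Gamma_y$ be the first path of $\mathcal O_{3\kappa/4}$, in some fixed order, from $B(y,r)$ to $B(y,5n)^c$, stopped on leaving $B(y,5n)$. Call $x\in n\mathbb Z^d$ *good* if all $\Gamma_y$ with $|y-x|\le n$ exist and are connected to each other in $\mathcal O_\kappa\cap B(x,10n)$. We show that $x=0$ is good with probability at least $1-\gamma$, provided $n$ is large in terms of $r_0$. This fixes the function $F$.

By (2.4), all $\Gamma_y$ with $|y|\le2n$ exist with probability $1-o(1)$. Put $s_i=2n-i\lfloor n/\log^2n\rfloor$. In round $i\geq 0$, add the extra cells with $s_{i+1}<|z|\le s_i$. Let $N_i$ be the number of clusters in $B(0,10n)$, before round $i$, that contain some $\Gamma_y$ with $|y|\le s_i$.

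Suppose that before round $i$ at least two clusters contain some $\Gamma_y$ with $|y|\le s_{i+1}$, and let $K$ be one of them. For each integer $s\in[s_{i+1}+3r,\,s_i-3r]$ there is $y$ with $|y|=s$ such that $B(y,r+1)$ meets both $K$ and another cluster counted by $N_i$. To see this, consider the paths $\Gamma_y$ with $|y|=s$:

- If $K$ contains none of them, take $y$ where $K$ crosses this sphere.
- If $K$ contains all of them, take $y$ where a second cluster crosses it.
- Otherwise, take adjacent points $y,y'$ of the sphere with $\Gamma_y\subset K$ and $\Gamma_{y'}\not\subset K$.

Wiring at most $Cr$ cells in $B(y,r+1)$ joins the two clusters. We get at least $\sqrt n$ independent attempts, each succeeding with probability at least $e^{-Cr}=n^{-o(1)}$. A union bound over $K$ shows that $N_{i+1}\le\max(1,N_i/2)$, except with probability $o(1/n)$. Since $N_0\le Cn^d$, we have $N_i=1$ after $C\log n$ rounds, and then still $s_i\ge n$.

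**Step 5: conclusion.** Apply Lemma 1.1 to the good points of $n\mathbb Z^d$, with $r'=\lfloor r_M/(20n)\rfloor$ and $s=(r')^{d-1}$. Since $n\le n_0$ and $s\gg\log M$, with probability at least $1-M^{-20d}$ all holes within distance $r_M$ of $Y$ have weight less than $s$. Then there is a free point within distance $n(r'+1)$ of every $y\in Y$. These free points are joined by free paths within distance $n(r'+s+1)$ of $Y$. For adjacent good points $x,x'$, the paths $\Gamma_x$ and $\Gamma_{x'}$ are connected in $B(x,10n)$. This produces the required dense set. ∎

## 3 Dominating the wired cells

We now show that wired and deleted cells can be produced by a small change of height, and we carry out the induction. Using (1.1), fix $C_1\ge1$ with
$$\mathbb P\Big[\max_{B(0,25)}|f|>C_1-1\Big]\le\gamma/4,$$
and set
$$\Lambda=2C_1/\rho_0,\qquad A=\Lambda+2,\qquad\delta=M^{-20d}.$$
Note that $2C_1+\rho\Lambda\le\Lambda$.

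For a set $U$ of cells, let $f^U$ equal $f\vee A$ on $\bigcup_{z\in U}B(z,12)$ and $f$ elsewhere. Let $U^+$ be the set of cells within distance $13$ of $U$.

**Lemma 3.1** $(U$ finite$)$. *For every bounded increasing function $F$ of finitely many values of $f$,*
$$\mathbb E[F(f^U)-F(f)]\le C^{|U|}\sum_{z\in U^+}\mathbb E[W_zF(f)]. \tag{3.1}$$
*The same holds conditionally on any noise variables located outside $U^+$.*

*Proof.* Let $g(s)=0\vee(s\wedge1)$ and $\beta=\prod_{z\in U}g\big(\min_{B(z,12)}f-A\big)$. This is an increasing function of the noise in $U^+$, and $\mathbb E\beta\ge c^{|U|}$ by (1.1) and Harris' inequality. Since $f^U=f$ whenever $\beta>0$,
$$\mathbb E[\beta F(f)]=\mathbb E[\beta F(f^U)]\ge\mathbb E[\beta]\,\mathbb E[F(f^U)].$$
So the left side of (3.1) is at most $c^{-|U|}\operatorname{Cov}(\beta,F(f))$.

Each noise variable affects a bounded number of factors of $\beta$. Hence $\beta$ is $CL_k^{-d/2}$-Lipschitz in each noise variable, and $C\sum_{z\in U^+}W_z-\beta$ is increasing. By Harris' inequality, $\operatorname{Cov}(\beta,F(f))\le C\sum_{z\in U^+}\mathbb E[W_zF(f)]$. The conditional version has the same proof. ∎

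**Corollary 3.2** $(0<\kappa\le\frac12)$. *There is a constant $C_2$, independent of $\kappa$, such that $f^{\mathcal B_\kappa}$ is stochastically dominated by $f+C_2\kappa$.*

*Proof.* Let $F$ be smooth, bounded and increasing, with bounded derivatives, depending on finitely many coordinates. Put $\Phi(\kappa,s)=\mathbb E[F(f^{\mathcal B_\kappa}+s)]$. Russo's formula and Lemma 3.1, applied given $\mathcal B_\kappa$ with $U=\{z\}$, yield
$$\partial_\kappa\Phi\le C\sum_z\mathbb E[W_zF(f^{\mathcal B_\kappa}+s)]=C\,\frac{d}{d\varepsilon}\Big|_{\varepsilon=0}\mathbb E\big[F((f+\varepsilon\bar q)^{\mathcal B_\kappa}+s)\big]\le C_2\,\partial_s\Phi .$$
The equality is Gaussian integration by parts. The last inequality uses $(f+\varepsilon)^{U}\le f^{U}+\varepsilon$ for $\varepsilon\ge0$. Hence $\Phi(\kappa,0)\le\Phi(0,C_2\kappa)$. ∎

From now on we fix $\kappa\in(0,\frac12)$ with $C_2\kappa\le\rho_0/2$ and $13^d\kappa\le\gamma/4$, and take $n_0$ from Proposition 2.1. We say that $\mathbf H(k,u)$ holds if the field $\psi$ has the following three properties, in which $t$ denotes an arbitrary deterministic real function on $\mathbb L$.

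**(H1)** $\mathbb P[\mathsf C(\{\psi\ge u+1\};0,2)]\le\delta$.

**(H2)** If $t\le u-1$, then $\mathbb P[\mathsf U(\{\psi\ge t\};0,2)]\ge1-\delta$.

**(H3)** If $t\le u+\Lambda$, then with probability at least $1-\delta$, at most $(13M)^d$ clusters of $\{\psi\ge t\}\cap B(0,6)$ meet both $B(0,2)$ and $B(0,4)^c$.

By stationarity these properties hold around every cell $y$, and the bounds on $t$ are only needed in $B(y,6)$. Because $t$ is arbitrary, we may apply them given $f$, to functions such as $t-f$. Note that $\mathbf H(1,0)$ holds trivially, since then $\psi=0$ and $B(0,6)$ has at most $(13M)^d$ sites.

**Proposition 3.3** $(M\ge M_0,\ k\ge1)$. *If $\mathbf H(k,u)$ holds, then $\mathbf H(k+1,v/\rho)$ holds for some $v$ with $|v-u|\le C_1$.*

*Proof.* The field playing the role of $\psi$ at stage $k+1$ is $\rho^{-1}\phi(M\,\cdot)$. We must therefore find $v$ such that, with all balls enlarged by the factor $M$, the field $\phi$ satisfies:

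- (H1) at height $v+\rho$;
- (H2) for $t\le v-\rho$;
- (H3) for $t\le v+\rho\Lambda$.

Define
$$v=\inf\big\{h:\ \mathbb P[\mathsf C(\mathcal O_0^h;0,n)]\le\gamma/2\text{ for some integer }10\le n\le n_0\big\}.$$
For $h=u+C_1$ and $n=10$, this probability is at most $\gamma/4+C\delta\le\gamma/2$, by (H1) and the choice of $C_1$. For $h\le u-C_1$, (H2) shows that each cell is good for $\mathcal O_0^h$ with probability at least $1-\gamma/4-13^d\kappa-\delta\ge1-\gamma$. By Lemma 1.1 and (1.2), $B(0,1)$ is then connected to infinity with probability at least $\frac12$. Hence $|v-u|\le C_1$.

**The subcritical estimate.** Let $h=v+\rho/2$, and choose $n\in[10,n_0]$ with $\mathbb P[\mathsf C(\mathcal O_0^h;0,n)]\le\gamma/2$. Put $f_{\mathcal D}=-(-f)^{\mathcal D}$. By Corollary 3.2 and symmetry, $f_{\mathcal D}$ dominates $f-\rho/2$.

Suppose that a crossing at scale $n$ in $\{\psi+f_{\mathcal D}\ge h\}$ visits a deleted cell $z$. Since $h+A\ge u+1$, the event $\mathsf C(\{\psi\ge u+1\};z,2)$ then occurs. A crossing that visits no deleted cell lies in $\mathcal O_0^h$. So
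$$\mathbb P[\mathsf C(\{\phi\ge v+\rho\};0,n)]\le\gamma/2+Cn_0^d\delta\le\gamma .$$
By Lemma 1.2 i), the corresponding probability at scale $2M$ is at most $\delta$.

**Dense clusters.** We claim that, for $Y$ as in Proposition 2.1,
$$\mathbb P\big[\{\phi\ge v-\rho\}\text{ contains a $(Y,r_M)$-dense set within distance $2(\log M)^d$ of }Y\big]\ge1-M^{-10d}. \tag{3.2}$$
Let $h=v-\rho/2$. Then (2.1) holds. Let $G\subset\mathcal O_\kappa^h$ be the dense set given by Proposition 2.1, and put $\mathcal O^*=\{\psi+f^{\mathcal B_\kappa}\ge h\}$. Since $h-A\le u-1$, (H2) shows that, except with probability $M^{d+1}\delta$, every cell within distance $6$ of a wired cell and within distance $2(\log M)^d$ of $Y$ is good for $\mathcal O^*$.

Let $U$ be the set of cells within distance $6$ of the wired cells met by $G$, and apply (1.2) to each component of $U$. Each component $P$ of $G\setminus\mathcal B_\kappa$ lies in $\mathcal O^*$. Suppose that $P$ is adjacent in $G$ to a wired cell $z$. If $P$ leaves $B(z,4)$, it meets the cluster that (1.2) provides at $z$. If not, all wired cells adjacent to $P$ in $G$ belong to one component of $U$, and we discard $P$.

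We obtain a connected subset of $\mathcal O^*$ at Hausdorff distance at most $13$ from $G$. The event in (3.2) is increasing, so Corollary 3.2, applied given $\psi$, proves (3.2).

Let $w=\lfloor\sqrt M\rfloor$. Apply (3.2) to $\lfloor w/2\rfloor$ parallel segments of length $\lceil 5.5M\rceil$, starting in $B(0,M/2)$ and at mutual distance at least $w$. The corresponding events are independent. So for $t\le v-\rho$, part (a) of $\mathsf U(\{\phi\ge t\};0,2M)$ fails with probability at most $2^{-cw}$.

**All long clusters.** Fix $t\le v+\rho\Lambda$ and let $\mathcal O=\{\phi\ge t\}$. Call a cell $y$ *tame* if at most $(13M)^d$ clusters of $\mathcal O\cap B(y,6)$ meet both $B(y,2)$ and $B(y,4)^c$. When $f\ge-C_1$ on $B(y,6)$, we have $t-f\le u+\Lambda$ there. So by (H3), each cell is tame with probability at least $1-\gamma$.

A *mark* is one of the clusters just counted, for a tame cell $y$ with $|y|\le2.5M+1$. There are at most $CM^{2d}$ marks. By Lemma 1.1, except with probability $e^{-cM}$,

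**(3.3)** *every path of $\mathcal O$ from $B(0,2M)$ to $B(0,4M)^c$ meets a mark before leaving $B(0,3M)$.*

Put $s_i=3M+iw$ for $0\le i\le i_0=\lfloor M/w\rfloor$, and $\mathcal F_i=\sigma(X_z:|z|\le s_i+1)$. The marks are $\mathcal F_0$-measurable, and we regard them as fixed. For a mark $S$, let $K_i(S)$ be its cluster in $\mathcal O\cap B(0,s_i)$. We say that $K_i(S)$ *survives* if it contains a site of norm $s_i$.

**Lemma 3.4** $(0\le i<i_0)$. *We have $\mathbb P[F_{i+1}\,|\,\mathcal F_i]\le\frac12$ in each of the following cases.*

*i) $F_i$ is the event that $K_i(S)$ survives and visits no cell $y$ with $|y|\le s_i-6$ that is good for $\mathcal O$.*

*ii) $t\le v-\rho$, and $F_i$ is the event that $K_i(S)$ and $K_i(T)$ survive and are distinct, for two marks $S$ and $T$.*

We first finish the proof of the proposition. In both cases $F_i\in\mathcal F_i$ and $F_{i+1}\subset F_i$. So $F_{i_0}$ occurs for some mark, or pair of marks, with probability at most $CM^{4d}2^{-i_0}$. Discard these events and assume (3.3).

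By i), every cluster of $\mathcal O\cap B(0,6M)$ that meets $B(0,2M)$ and $B(0,4M)^c$ visits a good cell $y$ with $|y|\le4M$. It therefore contains the path (a) of that cell. Hence there are at most $(13M)^d$ such clusters, which is the required form of (H3). If $t\le v-\rho$, then by ii) there is at most one such cluster. This is part (b) of $\mathsf U(\mathcal O;0,2M)$. All exceptional probabilities together are less than $\delta$. ∎

*Proof of Lemma 3.4.* All probabilities are conditional on $\mathcal F_i$. Write $s=s_i$, $r=r_M$ and $K=K_{i+1}(S)$. Let
$$Y=\{y\in\mathbb Z^d:\ s+w/5\le|y|\le s+4w/5\},\qquad I=[s+2w/5,\ s+3w/5].$$
Put $\chi_z=\exp(-\operatorname{dist}(|z|,I))$ if $s+2\le|z|\le s+w$, and $\chi_z=0$ otherwise. For $y\in Y$, let $\mathcal U_y$ consist of one shortest path of cells between each pair of cells, possibly equal, within distance $r$ of $y$.

For an event $E$ that is increasing in $f$, write $E^U$ for the event that $E$ holds with $f$ replaced by $f^U$. Apply Lemma 3.1 given $\psi$. Each $U\in\mathcal U_y$ has at most $Cr$ cells, $\chi_y\le e^{Cr}\chi_z$ for $z\in U^+$, and each cell lies in at most $Cr^{3d}$ of the sets $U^+$, counted with multiplicity. Since $\mathbb E[W_z1_E]\ge0$, we obtain
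$$\sum_{y\in Y}\chi_y\sum_{U\in\mathcal U_y}\mathbb P[E^U\setminus E]\le e^{Cr}\sum_z\chi_z\,\mathbb E[W_z1_E]. \tag{3.4}$$

Let $\mathcal R$ be the event that, for all $y\in Y$ and $U\in\mathcal U_y$, every cell of $U$ is good for $\{\psi+f^U\ge t\}$. In case ii), we also include in $\mathcal R$ the event of (3.2), and call the dense set $G$. The event $\mathcal R$ is independent of $\mathcal F_i$. Since $t-A\le u-1$, (H2) and (3.2) give $\mathbb P[\mathcal R^c]\le2M^{-10d}$.

We use the following increasing events.

- In case i), $E$ is the event that $K$ visits a cell $y\in Y$ with $f\ge A$ on $B(y,12)$.
- In case ii), $E$ is the event that $K$ is $(Y,r)$-dense.

In both cases, on $\mathcal R$, for each $y\in Y$ visited by $K$ there is $U\in\mathcal U_y$ such that $E^U$ holds. In case i), take $U=\{y\}$. In case ii), let $U$ join $y$ to a cell visited by $G$, and use (1.2). Let $N$ be the sum of $\chi_y$ over the cells $y\in Y$ visited by $K$. Then the left side of (3.4) is at least $\mathbb E[N;\mathcal R\setminus E]$.

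To bound the right side, explore $K$ given $\psi$, revealing one at a time the layer-$k$ noise in the cells within distance $13$ of a cell visited by $K$. This determines $E$. Let $\mathcal M$ and $V$ be the sums of $\chi_zW_z$ and of $\chi_z^2$ over the revealed cells. Then $V\le C(N+1)$, because $\chi\le e^{-w/5}$ outside $Y$.

For $\mu>0$ we have $\mathbb E[e^{-\mu\mathcal M-\mu^2V/2}]=1$, and therefore $\mathbb E[(-\mathcal M-\mu V/2)_+]\le1/\mu$. The unrevealed $W_z$ are centered given the exploration. Hence
$$\sum_z\chi_z\mathbb E[W_z1_E]=-\mathbb E[\mathcal M;E^c]\le C\mu\,\mathbb E[N+1;E^c]+1/\mu .$$
Insert this in (3.4), with $\mu=e^{-C'r}$ and $C'$ large. This gives
$$\mathbb E[N;\mathcal R\setminus E]\le\tfrac12\mathbb E[N;E^c]+e^{Cr}.$$
Since $N\le CM^d$, we conclude that $\mathbb E[N;\mathcal R\setminus E]\le CM^d\,\mathbb P[\mathcal R^c]+2e^{Cr}=M^{o(1)}$. If $K$ survives, then $N\ge w/6$. Consequently, uniformly as $M\to\infty$,
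$$\mathbb P[K\text{ survives},\ E^c]=o(1). \tag{3.5}$$
On $E\cap\mathcal R$, the cell $y$ in case i) is good for $\mathcal O$, because $f^{\{y\}}=f$. This proves i).

For ii), apply (3.5) to both $S$ and $T$. It remains to bound the probability that $K_{i+1}(S)$ and $K_{i+1}(T)$ are distinct and both $(Y,r)$-dense. Use (3.4) for the event $E'$ that $S$ and $T$ are connected in $\mathcal O\cap B(0,s_{i+1})$. If both clusters are dense and $\mathcal R$ holds, then by (1.2) every $y\in Y$ admits $U\in\mathcal U_y$ for which $(E')^U$ holds. By the Cauchy–Schwarz inequality, the probability in question is at most
$$\mathbb P[\mathcal R^c]+e^{Cr}\Big(\sum_z\chi_z^2\Big)^{1/2}\Big/\sum_{y\in Y}\chi_y\ \le\ 2M^{-10d}+Ce^{Cr}M^{-1}=o(1).\qquad∎$$

## 4 Crossing probabilities near $h_*$

We return to the original lattice. Starting from $u_1=0$, Proposition 3.3 yields numbers $u_k$ such that $\mathbf H(k,u_k)$ holds for all $k$. The heights $h_k=\sigma_ku_k$ satisfy $|h_{k+1}-h_k|\le C_1\sigma_k$. They converge to a finite limit $\bar h$, and $|\bar h-h_k|\le\Lambda\sigma_k/2$.

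**Lemma 4.1** $(k\ge1,\ s\ge\Lambda)$. *For $L=2L_k$, and for every $L\ge L_{k+1}$, and for every function $t\le\bar h-s\sigma_k$, the events*
$$\mathsf C(\{\varphi^{k-1}\ge\bar h+s\sigma_k\};0,L)\qquad\text{and}\qquad\mathsf U(\{\varphi^{k-1}\ge t\};0,L)^c$$
*both have probability at most $\delta\wedge e^{-s^2}$.*

*Proof.* By Lemma 1.2 it suffices to treat $L=2L_k$. The bound $\delta$ follows from (H1) and (H2). It implies the bound $e^{-s^2}$ for $s\le\Lambda'$, where $\Lambda'\geq 2\Lambda/\rho_0$ is a large constant chosen before $M$.

For $s>\Lambda'$ we use induction on $k$. Both events are empty when $k=1$. Write $s\sigma_{k+1}=2s'\sigma_k$, so that $s'=s\rho/2\ge\Lambda$. Condition on $f_k$, and use (1.1) and the induction hypothesis. The two events for the field $\varphi^k$, with margin $s\sigma_{k+1}$ but at scale $2L_k$, then have probability at most
$$e^{-s'^2}+Ce^{-cs'^2}\le e^{-c's^2}\le\gamma .$$
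At scale $2L_{k+1}$, Lemma 1.2 improves this to $CM^de^{-c''s^2M}\le e^{-s^2}$. ∎

*Proof of Theorem 0.1.* Constants may now depend on $M$ and $\rho$. Given $L\ge M^2$, choose $k$ with $L_{k+1}\le L<L_{k+2}$, so that $\sigma_k\asymp L^{-a/2}$. Put $\lambda=(h-\bar h)L^{a/2}$ and $\zeta=\varphi-\varphi^{k-1}$. The field $\zeta$ is independent of $\varphi^{k-1}$. Summing (1.1) over the layers gives
$$\mathbb P\Big[\max_{B(0,9L)}|\zeta|\ge s\sigma_k\Big]\le Ce^{-cs^2}. \tag{4.1}$$
Condition on $\zeta$, and apply (4.1) and Lemma 4.1 with $s=|h-\bar h|/(2\sigma_k)$. When $s<\Lambda$, the following bounds are trivial, so in all cases
$$p_L(h)\le Ce^{-c\lambda_+^2},\qquad1-p_L(h)\le\mathbb P[\mathsf U(\{\varphi\ge h\};0,L)^c]\le Ce^{-c\lambda_-^2}. \tag{4.2}$$

For the lower bounds, let $s=\Lambda+|h-\bar h|/\sigma_k$. By (4.1), the symmetric event $\{\max_{B(0,9L)}|\zeta|\le C\sigma_k\}$ has probability at least $\frac12$ for large $C$. Shift the layer-$k$ noise in $B(0,10L)$ by $\pm C'sL_k^{-d/2}$. This shift has norm at most $C''s$. By the Cameron–Martin formula, each of the events
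$$\{\zeta\ge s\sigma_k\text{ on }B(0,9L)\},\qquad\{\zeta\le-s\sigma_k\text{ on }B(0,9L)\}$$
has probability at least $ce^{-Cs^2}$. Combine this with Lemma 4.1 at margin $\Lambda\sigma_k$. We find that $p_L(h)$ and $1-p_L(h)$ are both at least $ce^{-C\lambda^2}$. By monotonicity in $h$, this proves (0.3) with $\bar h$ in place of $h_*$.

It remains to identify $\bar h$. For $h>\bar h$ there is no percolation, by (4.2). Let $h<\bar h$. If $\mathsf U(\{\varphi\ge h\};0,2^jL)$ holds for all $j\ge0$, then the paths (a) at consecutive scales are connected. So an infinite cluster meets $B(0,L)$, and it contains every path from $B(0,L)$ to $B(0,2L)^c$. By (4.2), for $|\lambda|\ge1$,
$$\mathbb P\Big[\bigcup_{j\ge0}\mathsf U(\{\varphi\ge h\};0,2^jL)^c\Big]\le\sum_{j\ge0}Ce^{-c\lambda^22^{ja}}\le C'e^{-c\lambda^2}. \tag{4.3}$$
This is less than $1$ for large $L$. Hence $h_*=\bar h$. ∎

*Proof of Theorem 0.2.* Note that $\lambda^2=(L/\xi(h))^a$. The upper bound in (0.4) follows from (4.2) when $h>h_*$, and from (4.3) when $h<h_*$, both applied at scale $L/2$.

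For the lower bound, repeat the shift above with a positive sign in $B(0,3.5L)$ and a negative sign in $B(0,10L)\setminus B(0,3.5L)$. By Lemma 4.1, with probability at least $ce^{-C\lambda^2}$ the level set crosses the annulus at scale $L$ but not the annulus at scale $4L$. Some $x\in B(0,L)$ then has a finite cluster that leaves $B(x,L)$. A union bound completes the proof of (0.4).

The first lower bound in (0.5) follows from $p_L(h_*)\ge c$ and a union bound. For the second, take $L=C\xi(h_*-\varepsilon)$ with $C$ large. By (4.3), an infinite cluster meets $B(0,L)$ with probability at least $\frac12$, and we again use a union bound.

For the upper bounds in (0.5), it suffices to show that
$$\mathbb P[0\overset{\ge h}{\longleftrightarrow}B(0,5L_K)^c]\le Ce^{-cK}\qquad\text{whenever }K\ge1\text{ and }h\ge h_*-\sigma_K. \tag{4.4}$$
Let $E_k$ be the complement of $\mathsf C(\{\varphi^{k-1}\ge h_*+\Lambda\sigma_k\};0,2L_k)$, and let $Y_k=\max_{B(0,5L_k)}f_k$. The event $E_k$ depends only on the noise of the layers $j<k$ at sites of norm between $L_k$ and $5L_k$. The variable $Y_j$ depends only on the noise of layer $j$ in $B(0,6L_j)$. So all the $E_k$ and $Y_j$ are independent.

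Put $V_k=\sum_{j>k}\rho^{j-k}(Y_j)_+$. If, for some $k\le K$, the event $E_k$ occurs and $Y_k+V_k\le-(\Lambda+1)$, then the connection in (4.4) is absent. Moreover,
$$\sum_{k\le K}V_k\le C\sum_{j\ge1}\rho^{(j-K)_+}(Y_j)_+ .$$
By (1.1) and the exponential Chebyshev inequality, there is $C_3$ such that $\sum_{k\le K}V_k\le C_3K$ with probability at least $1-e^{-K}$. In that case $V_k\le2C_3$ for at least $K/2$ indices $k\le K$.

Reveal the $Y_j$ with $j>K$, and then the pairs $(E_k,Y_k)$ for $k=K,K-1,\dots,1$. The variable $V_k$ is known before step $k$. At each step, the event $E_k\cap\{Y_k\le-(\Lambda+1+2C_3)\}$ has conditional probability at least $c$, by (1.1) and Lemma 4.1. Hence the probability in (4.4) is at most $e^{-K}+(1-c)^{K/2}$. ∎

**Remark 4.2.** 1) Separation of scales is needed because Proposition 2.1 must take effect before the next layer becomes visible. The resulting $M_0$ is very large, so $a$ is very small.

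2) Our proof gives nothing for fields with comparable fluctuations at all neighboring scales, such as the massless free field. For the free field on $\mathbb Z^3$, both continuity of the transition and the value of the correlation length exponent are left open. □
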